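\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}
\setlist{nosep}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}
\newtheorem{note}{Note}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\gap}{\operatorname{gap}}

\title{Vital Edges for $(s,t)$-mincut in Truly Subcubic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a directed graph on $n$ vertices with polynomially bounded integer capacities, a source $s$, and a sink $t$. The vitality of an edge is the amount by which its failure lowers the capacity of $(s,t)$-mincut. Baswana and Bhanja [ICALP 2024] compute all vitalities with $\cO(n)$ maximum flows. On dense graphs this takes $n^{3+o(1)}$ time, even with an almost-linear time flow algorithm. We break this cubic barrier.

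\noindent\textbf{1. Vital Edges:} A randomized algorithm computes the vitality of every edge, and a mincut for every vital edge, in $\cO(n^{2.96})$ time. With the matrix multiplication bounds of 2026, the time is $n^{47/16+o(1)}$.

\noindent\textbf{2. Batches of Mincuts:} Any $n$ mincut instances on $G$ can be solved together within the same time. This gives the first truly subcubic algorithm for single-source maximum flow, and the first truly subquartic algorithm for all-pairs maximum flow, in directed weighted graphs.

\noindent\textbf{3. Lower Bounds:} Computing all vitalities is at least as hard as single-source maximum flow, and hence as triangle detection and Orthogonal Vectors.
\end{abstract}

\section{Introduction}
The loss of one edge can change the answer to a graph problem, and finding the edges whose loss matters is a basic form of sensitivity analysis. In this article, we give the first truly subcubic algorithm that finds all such edges for $(s,t)$-mincut in a directed weighted graph. It rests on a more general result: many mincut instances on one dense graph can be solved together polynomially faster than one at a time.

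Let $G=(V,E)$ be a directed graph with $n$ vertices, $m$ edges, and no parallel edges. Each edge $e$ has a positive integer capacity $w(e)\le n^{\cO(1)}$. For $C\subseteq V$, let $c(C)$ be the total capacity of the edges leaving $C$. We call $C$ an $(s,t)$-cut if $s\in C$ and $t\notin C$, and we write $f^*$ for the least capacity of an $(s,t)$-cut.

\begin{definition}[vitality]
The \emph{vitality} of an edge $e$ is the decrease in $f^*$ caused by deleting $e$. The edge is \emph{vital} if this decrease is positive. A \emph{mincut for $e$} is a cheapest $(s,t)$-cut among those that $e$ leaves.
\end{definition}

In undirected graphs, $\cO(n)$ maximum flows suffice to find the most vital edge \cite{ACN} and even all vitalities \cite{AFLR}. Baswana and Bhanja \cite{BB} proved the same bound for directed graphs. With the flow algorithm of Chen et al.\ \cite{CKL}, their algorithm takes $nm^{1+o(1)}$ time. We know of no faster algorithm for general graphs.

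\begin{question}\label{q:vital}
Can all vital edges of $G$ be computed in $\cO(n^{3-\eps})$ time for some constant $\eps>0$?
\end{question}

The same barrier appears whenever many flows are needed in one directed graph. The fastest known algorithm for all-pairs maximum flow treats each pair separately and takes $n^{4+o(1)}$ time. Trabelsi \cite{Tra} recently showed that the answers can be \emph{verified} in $\cO(n^{3.614})$ time if a certificate is supplied.

\begin{question}\label{q:batch}
Can $n$ mincut instances on $G$ be solved in $\cO(n^{2-\eps})$ time per instance?
\end{question}

\subsection{Our results}
We answer both questions positively. Let $\omega$ be the exponent of matrix multiplication. Let $\alpha$ be the largest number such that an $N\times N^\alpha$ matrix and an $N^\alpha\times N$ matrix can be multiplied in $N^{2+o(1)}$ operations. Throughout, $\eps$ is a constant with
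\[
0<\eps\le 1/16,\qquad 8\eps\le\alpha,\qquad 12\eps\le 3-\omega .
\]
The bounds $\omega<2.372$ and $\alpha>0.321$ of \cite{VXXZ} allow $\eps=0.0401$. The recent bounds $\omega\le 9/4$ and $\alpha\ge1/2$ \cite{Ope,Uzn,ABZ} allow $\eps=1/16$. Our algorithms are correct with high probability (w.h.p.), and their running times hold in expectation.

\paragraph*{A. Algorithm for Vital Edges}
\begin{theorem}[All Vital Edges]\label{thm:vital}
The vitality of every edge of $G$, and a mincut for every vital edge, can be computed in $n^{3-\eps+o(1)}$ time.
\end{theorem}
The mincuts are given as pointers into a list of $\cO(n\log n)$ cuts. From this output, the construction in \cite{BB} builds a mincut cover, and the sensitivity oracles that report the capacity and the cut after an edge failure, in $\cO(m\log n+n^2)$ further time. So their preprocessing also becomes truly subcubic.

\paragraph*{B. Batches of Mincuts}
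\begin{theorem}[Batch of Mincuts]\label{thm:batch}
Given $G$ and $n$ vectors $b\in\mathbb Z^V$ with polynomially bounded entries, we can minimize $c(C)+\sum_{u\in C}b_u$ over $C\subseteq V$, for all these vectors, in $n^{3-\eps+o(1)}$ total time.
\end{theorem}
A very negative or very positive $b_u$ forces $u$ into or out of $C$. This gives the following corollary; see also Table \ref{tab}.
\begin{corollary}
The maximum flow values from one vertex to all others can be computed in $n^{3-\eps+o(1)}$ time, and those between all pairs in $n^{4-\eps+o(1)}$ time.
\end{corollary}

\paragraph*{C. Lower Bounds}
One would most like to find all vitalities with polylogarithmically many maximum flows. This would have strong consequences.
\begin{theorem}\label{thm:lower}
Suppose all vitalities can be computed in time $T(n,m)\ge n+m$. Then single-source maximum flow takes time $\cO(T(n+2,m+2n))$, triangle detection takes time $\cO(T(\cO(n),\cO(n^2)))$, and Orthogonal Vectors on $n$ vectors of dimension $d$ takes time $\cO(T(\cO(n+d),\cO(nd)))$.
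\end{theorem}

\begin{note}
Theorem \ref{thm:vital} improves on $nm^{1+o(1)}$ only when $m$ exceeds $n^{2-\eps}$. Unlike the reduction in \cite{BB}, it is randomized and needs bounded integer capacities. We do not close the gap between $n^{3-\eps}$ and the time $n^{\omega}$ of triangle detection.
\end{note}

\begin{table}[ht]
\centering\small
\begin{tabular}{|l|c|c|c|}
\hline
\textbf{Dense directed graphs} & Previous & \textbf{New}, with \cite{VXXZ} & \textbf{New}, with \cite{Ope,Uzn}\\ \hline
All vital edges & $n^{3+o(1)}$ \cite{BB,CKL} & $\cO(n^{2.96})$ & $n^{2.9375+o(1)}$\\
Single-source maximum flow & $n^{3+o(1)}$ \cite{CKL} & $\cO(n^{2.96})$ & $n^{2.9375+o(1)}$\\
All-pairs maximum flow & $n^{4+o(1)}$ \cite{CKL} & $\cO(n^{3.96})$ & $n^{3.9375+o(1)}$\\ \hline
\end{tabular}
\caption{Running times for polynomially bounded integer capacities.}\label{tab}
\end{table}

\subsection{Related works}
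\paragraph*{Many Mincuts in One Graph:} All-pairs mincuts in undirected graphs \cite{ALPS} and global mincut in directed graphs \cite{FLSW} can be computed in almost-linear time. For unit capacities, directed all-pairs maximum flow takes $\cO(m^\omega)$ time \cite{CLL}. Conditional lower bounds for the directed problem appear in \cite{KT,AGI}.

\paragraph*{Flows Described by Potentials:} The closest work to Theorem \ref{thm:batch} is \cite{Tra}. It describes a flow by vertex potentials and checks many such flows by matrix multiplication, adapting the dominance product \cite{Mat}. We use the same two ideas, but must also find the potentials. Van den Brand, Song, and Weng \cite{BSW} compute one flow in subquadratic space, though not in subquadratic time.

\paragraph*{Techniques:} Our smoothing follows the principle of Lee and Sidford \cite{LS} that an interior point method should spend total weight about $n$ on the edges. Treating individually only the edges that change much is the idea behind robust interior point methods \cite{BLL}. Other borrowed tools are credited where they are used.

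\subsection{Organization of the manuscript}
Section \ref{sec:prelim} fixes notation and four subroutines. Section \ref{sec:reduction} derives Theorem \ref{thm:vital} from Theorem \ref{thm:batch}, whose proof takes the next four sections. We smooth the cut function and follow its minimizer in small steps as the smoothing is removed (Section \ref{sec:smooth}). We group the edges into rectangles whose edges behave alike (Section \ref{sec:rect}). A random skeleton certifies that most edges of a rectangle barely stretch, and we list the others (Section \ref{sec:skeleton}). Each step then reduces to a few sparse flow problems (Section \ref{sec:step}). Section \ref{sec:lower} proves Theorem \ref{thm:lower}.

\section{Preliminaries}\label{sec:prelim}
We assume that $n$ is large and use the following notation.
\begin{itemize}
\item $A\lesssim B$ means $A\le n^{o(1)}B$.
\item $k=n^{1-8\eps}$, $\beta=n^{1-6\eps}$, $J=\lceil n^{2\eps}\rceil$, $Z=\log^2n$, $B=Z^4$, and $\Lambda=2^{\log^{2/3}n}$.
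\item $\psi(x)=x^2$ for $|x|\le1$ and $\psi(x)=2|x|-1$ otherwise. It is convex, and $\psi(Kx)\le K^2\psi(x)$ for $K\ge1$.
\item The \emph{$d$-core} of a graph is what remains after repeatedly deleting vertices of degree less than $d$.
\end{itemize}

\paragraph*{Precision:} A quantity is \emph{negligible} if it is smaller than every inverse polynomial in $n$. Numbers have polylogarithmically many bits, and convex programs are solved with negligible error. We omit negligible additive terms and treat computed minimizers as exact. The functions $\Phi_\tau$ of Section \ref{sec:smooth} have curvature at least $n^{-\cO(1)}$ along every edge. So a computed minimizer is negligibly close to a true one along every edge, and errors do not accumulate from one minimization to the next. The probability bounds of Section \ref{sec:skeleton} remain valid if the tolerances in them are halved, so rounding does not affect them.

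\paragraph*{Batched subroutines:} We run the $n$ instances of Theorem \ref{thm:batch} in lockstep. The \emph{cost} of an operation is its total time divided by $n$. Let $A$ be an $n\times n$ matrix common to all instances. A \emph{rectangle} $R$ is a submatrix $A[X,Y]$, and we put $n_R=|X|+|Y|$. If $A$ is a $0/1$ matrix, we view $R$ as a bipartite graph on disjoint copies of $X$ and $Y$.

\begin{lemma}[Products]\label{lem:prod}
Suppose each instance names rectangles with $\sum n_R\lesssim n$, and one vector for each. All the matrix--vector products can be computed at cost $\lesssim n\beta$.
\end{lemma}
\begin{proof}
Rectangles with $n_R\le\beta$ are handled directly. Each instance has $\lesssim n^{6\eps}$ others. We pad their vectors with zeros and use $\lesssim n^{6\eps}$ products of $n\times n$ matrices for the whole batch. The cost is $\lesssim n^{6\eps+\omega-1}\le n\beta$.
\end{proof}

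The next three lemmas use standard techniques and are proved in Appendix \ref{app}. In the first two, an explicit list of edges may be deleted from each rectangle, at extra cost nearly linear in the length of the list.

\begin{lemma}[Listing]\label{lem:list}
For $d\ge k$, the edges outside the $d$-core of a rectangle can be listed w.h.p.\ at cost $\lesssim nd$. Each round of such requests has an additional overhead of cost $\lesssim nk$.
\end{lemma}

\begin{lemma}[Sparsification]\label{lem:spars}
Given rectangles with $\sum n_R\lesssim n$, we can find, w.h.p.\ and at cost $\lesssim n\beta$, a reweighted subgraph of each with $\lesssim n_R$ edges that preserves the form $\sum_{uv}(\zeta_u-\zeta_v)^2$ within a factor $2$.
\end{lemma}

\begin{lemma}[Convex programs]\label{lem:convex}
Consider a sum of $M$ convex functions, each of one variable or of the difference of two, and each restricted to an interval. Suppose the intervals and Lipschitz constants are polynomially bounded, each function can be evaluated in time $\lesssim 1$, and a feasible point is given. The sum can be minimized in time $\lesssim M$. We may also require that a second such sum be at most a given bound, if the given point satisfies this with slack $1$.
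\end{lemma}

\section{From Vital Edges to Batches of Mincuts}\label{sec:reduction}
For distinct vertices $u,v$, let $C_{uv}$ be a cheapest $(s,t)$-cut that contains exactly one of them. Baswana and Bhanja \cite{BB} showed that these cuts determine all but $n-1$ vitalities. We recall their argument.

The vitality of $e$ is $\max\{0,f^*+w(e)-c(C)\}$, where $C$ is a mincut for $e$. Take a maximum flow in which at most $n-1$ edges are neither empty nor saturated. It is obtained from any maximum flow in $\cO(m\log n)$ time by cancelling cycles of such edges with dynamic trees \cite{ST}. Empty edges are not vital. The $n-1$ exceptional edges are handled by one batch. If $e=(u,v)$ is saturated, every $(s,t)$-cut that $e$ enters has capacity at least $f^*+w(e)$. So its vitality is $\max\{0,f^*+w(e)-c(C_{uv})\}$, and if this is positive then $C_{uv}$ is a mincut for $e$.

In \cite{BB}, the cuts $C_{uv}$ come from $\cO(n)$ flows computed one after another. To use batches, we take random pivots, as in \cite{AKT}.

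\begin{lemma}\label{lem:pivot}
All cuts $C_{uv}$ can be computed w.h.p.\ with $\cO(\log n)$ batches and $\cO(n^2\log n)$ further time.
\end{lemma}
\begin{proof}
Scale the capacities by a large polynomial and add small random integer vertex weights to the cost of a cut. By the isolation lemma \cite{MVV}, w.h.p.\ every $C_{uv}$ is now unique.

We maintain a partition of $V$, initially $\{V\}$. In a round, each part $U$ picks a uniformly random pivot $x\in U$. We compute $C_{xu}$ for all $u\in U\setminus\{x\}$, using two instances for each $u$. Then $x$ becomes a singleton, and the other vertices of $U$ are grouped by the cut $C_{xu}$.

Suppose $C_{xu}\ne C_{xv}$ and $C_{xu}$ is not the costlier of the two. Then $C_{xu}$ separates $u$ from $v$, since otherwise it separates $x$ from $v$ and equals $C_{xv}$ by uniqueness. Any cut separating $u$ from $v$ separates $x$ from one of them. Hence $C_{uv}=C_{xu}$. So we learn $C_{uv}$ when $u$ and $v$ are parted.

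In a triple of vertices, at most one choice of pivot keeps the other two together, since otherwise one cut would separate all three pairs. So the expected number of pairs of $U$ that stay together is at most $\binom{|U|}{3}/|U|\le\binom{|U|}{2}/3$. Thus $\cO(\log n)$ rounds suffice w.h.p.
\end{proof}

Lemma \ref{lem:pivot} and Theorem \ref{thm:batch} together give Theorem \ref{thm:vital}.

\section{A Smoothed Cut Function}\label{sec:smooth}
Fix one instance. Twice $c(C)$ equals the capacity crossing $C$ in either direction plus a linear function of $C$. So, after changing $b$, the task is to minimize
\[
F(\pi)=\sum_u b_u\pi_u+\sum_{(u,v)\in E}w(u,v)\,|\pi_u-\pi_v|
\]
over $\pi\in\{0,1\}^V$. We multiply $w$ and $b$ by $n+1$ and add $1$ to every $b_u$, so that no $b_u$ is zero. From now on $\pi$ ranges over $[0,1]^V$. Rounding $\pi$ at a uniformly random threshold preserves $F$ in expectation. Hence it suffices to find $\pi$ with $F(\pi)\le\min F+n^{-c}$ for a large constant $c$. The rounded point is then optimal w.h.p., and Lemma \ref{lem:prod} gives its value.

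\subsection{The smoothing}
Let $\rho$ range over the powers of two between a small $\rho_{\min}=n^{-\cO(1)}$ and the largest capacity. We split each edge $(u,v)$ into \emph{strands} $e=(u,v,\rho)$, one for each $\rho\le w(u,v)$, and write $\rho_e=\rho$ and $d_e(\pi)=\pi_u-\pi_v$. The strands of an edge have a common multiplicity $\nu_e\in[1/2,2]$ such that $\sum\nu_e\rho_e=w(u,v)$. The strands with a given $\rho$ form a $0/1$ matrix common to all instances.

Each pair $i=(u,\rho)$ has a parameter $\tau_i>0$. For $e=(u,v,\rho)$, let $\tau_e$ be the vector of all $\tau_{u,\rho'}$ and $\tau_{v,\rho'}$ with $\rho'\le\rho$. Define the \emph{temperature} $\theta_e=\|\tau_e\|_2$, the \emph{radius} $a_e=\theta_e/\rho_e$, and
\[
\phi_e(d)=\nu_e\theta_e\ln\bigl(2\cosh(d/a_e)\bigr),\qquad
\Phi_\tau(\pi)=\sum_u b_u\pi_u+\sum_e\phi_e(d_e(\pi)).
\]
The function $\phi_e$ is jointly convex in $(d,\theta_e)$ and increasing in $\theta_e$. So $\Phi$ is jointly convex in $(\pi,\tau)$, and $\Phi_\tau\ge\Phi_0=F$. With $z=d/a$ and $q=\exp(-2|z|)$, differentiation gives $\phi'=\nu\rho\tanh z$ and
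\begin{equation}\label{eq:der}
\phi''=\Theta\Bigl(\frac{\theta q}{a^2}\Bigr),\quad
\partial_\theta\phi=\Theta((1+|z|)q),\quad
|\partial_\theta\phi'|=\cO\Bigl(\frac{|z|q}{a}\Bigr),\quad
\partial_\theta^2\phi=\cO\Bigl(\frac{z^2q}{\theta}\Bigr).
\end{equation}
If $|z|>Z$, then $q$ is negligible. If $|z|=\cO(Z)$, then changing $d$ by $\cO(a)$ and $\theta$ by a factor $1\pm Z^{-2}$ changes $q$ by only a constant factor. We use both facts without further comment.

At a minimizer $\pi$ of $\Phi_\tau$, define the \emph{loads}
\[
N_i=\frac{\partial\Phi}{\partial\tau_i}=\sum_{e:\ \tau_i\text{ occurs in }\tau_e}\frac{\tau_i}{\theta_e}\,\partial_\theta\phi_e=\cO(n\log n).
\]
For a target $\mu>0$, we want every $x_i=\tau_i(1+N_i)/\mu$ to be close to $1$. We measure the imbalance by $I$ and correct it by $\Delta$, where
\[
I=\sum_i\min\{(1-x_i)^2,|1-x_i|\},\qquad \Delta_i=Z^{-2}\tau_i\max\{-1,1-x_i\}.
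\]
Let $\Delta_e$ be the part of $\Delta$ that corresponds to $\tau_e$, and let $\delta_e=\|\Delta_e\|_2/\theta_e\le Z^{-2}$. Checking the cases $x_i\le2$ and $x_i>2$ gives $\sum_i(x_i+1)(\Delta_i/\tau_i)^2\le3Z^{-4}I$. Hence
\begin{equation}\label{eq:delta}
\sum_e\theta_e\delta_e^2\,\partial_\theta\phi_e=\sum_iN_i\Delta_i^2/\tau_i\le3Z^{-4}\mu I .
\end{equation}
Let $U(\tau)=\min_\pi\Phi_\tau(\pi)+\sum_i(\tau_i-\mu\ln\tau_i)$ and $\gap(\tau)=(U(\tau)-\inf U)/\mu$.

\begin{lemma}\label{lem:balance}
If all $\tau_i\ge\mu/n^2$, then
\[
F(\pi)\le\min F+\mu\sum_ix_i,\qquad \gap(\tau)=\cO(I\log n),\qquad \gap(\tau+\Delta)\le\gap(\tau)-I/(2Z^2).
\]
\end{lemma}
\begin{proof}
Joint convexity gives $\min\Phi_{\tau'}\ge\Phi_\tau(\pi)+\sum N_i(\tau_i'-\tau_i)$ for all $\tau'\ge0$. Taking $\tau'=0$ proves the first claim. Substituting this bound into $U(\tau')$ and minimizing over $\tau'$ gives $\gap(\tau)\le\sum(x_i-1-\ln x_i)$. The second claim follows because $x_i\ge n^{-2}$.

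For the third, keep $\pi$ fixed and move from $\tau$ to $\tau+\Delta$. The first-order change in $U$ is $\mu\sum(x_i-1)\Delta_i/\tau_i=-\mu I/Z^2$. By \eqref{eq:der}, the second derivative of $\phi_e$ along the segment is $\cO(Z)\theta_e\delta_e^2\,\partial_\theta\phi_e$. So by \eqref{eq:delta}, the second-order terms, including those of the logarithms, total $\cO(\mu I/Z^3)$.
\end{proof}

\subsection{The schedule}
An \emph{epoch} replaces $\tau$ by $\tau+\Delta$ and finds the new minimizer. We begin with all $\tau_i$ equal to $\mu=\mu_0$, a large polynomial. For each value of $\mu$ we run polylogarithmically many epochs, and then multiply $\mu$ by $1-n^{-3\eps}$. We stop at $\mu=n^{-c-2}$, and we choose $\rho_{\min}\le n^{-c-4}$.

A parameter decreases only when $x_i>1$ and increases only when $x_i<1$. So $\mu/n^2\le\tau_i\le2\mu_0$ throughout. While $\mu=\mu_0$, we have $\sum_e|\phi_e'|<1$ on the whole cube. The minimizer is then simply the indicator of $\{u:b_u<0\}$.

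\begin{lemma}\label{lem:schedule}
There are $\lesssim n^{3\eps}$ epochs. Every epoch with $\mu<\mu_0$ starts with $I\lesssim\beta$. At the end, $F(\pi)\le\min F+n^{-c}$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:balance}, an epoch multiplies the gap by $1-1/\operatorname{polylog}n$, and $I\le2Z^2\gap(\tau)$. So each value of $\mu$ ends with $I\le1$, and hence with all $x_i\le2$. This gives the last claim. Decreasing $\mu$ now changes each $x_i$ by $\cO(n^{-3\eps})$, after which $I\lesssim n\cdot n^{-6\eps}=\beta$. Thus the gap is $\lesssim\beta$, and it does not increase until $\mu$ changes again.
\end{proof}

It remains to execute one epoch at cost $\lesssim n^{2-4\eps}$. We divide $w,b,\rho,\tau$ by $\mu$, so that $\mu=1$. We split the epoch into $J$ \emph{steps}. Let $\tau^j=\tau+(j/J)\Delta$, let $\pi^j$ minimize $\Phi_{\tau^j}$, and let $p=\pi^0$. Step $j$ computes $\pi^{j+1}$ from $\pi^j$. The symbols $\theta_e,a_e,q_e$ refer to the start of the epoch, and $q_e^j$ refers to $(\tau^j,\pi^j)$.

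\begin{lemma}[Movement]\label{lem:move}
For every step $j$, we have $\sum_e\theta_eq_e^j\,\psi\bigl(d_e(\pi^{j+1}-\pi^j)/a_e\bigr)\lesssim\beta/J^2$.
\end{lemma}
\begin{proof}
Fix $i<j$. Put $d_e^i=d_e(\pi^i)$ and $\xi_e=(d^j_e-d^i_e)/a_e$, and let $\phi_{e,i}$ be $\phi_e$ under $\tau^i$. Adding the optimality conditions of $\pi^i$ and $\pi^j$ gives
\[
\sum_e\bigl(\phi_{e,j}'(d_e^j)-\phi_{e,j}'(d_e^i)\bigr)(d_e^j-d_e^i)\le\sum_e\bigl(\phi_{e,i}'(d_e^i)-\phi_{e,j}'(d_e^i)\bigr)(d_e^j-d_e^i).
\]
By \eqref{eq:der}, a term on the left is $\Omega(\theta_e(q_e^i+q_e^j)\psi(\xi_e))$. A term on the right is at most $\theta_eq_e^i\,y_e|\xi_e|$, where $y_e=\cO(Z\delta_e(j-i)/J)=o(1)$. For any constant $c_0>0$ we have $y_e|\xi_e|\le c_0\psi(\xi_e)+\cO(y_e^2)$. Therefore
\begin{equation}\label{eq:move}
\sum_e\theta_e(q_e^i+q_e^j)\psi(\xi_e)\lesssim\Bigl(\frac{j-i}{J}\Bigr)^2\sum_e\theta_eq_e^i\delta_e^2 .
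\end{equation}
For $i=0$, the right side is $\lesssim\beta$ by \eqref{eq:delta}. In this case each strand has either $|\xi_e|\le1$ and $q_e^j=\cO(q_e)$, or $\delta_e^2\le\psi(\xi_e)$. So $\sum_e\theta_eq_e^j\delta_e^2\lesssim\beta$ for every $j$. Now apply \eqref{eq:move} to consecutive indices.
\end{proof}

\section{A Decomposition into Rectangles}\label{sec:rect}
We use a well-separated pair decomposition \cite{CK}. Define $a_u(\rho)=(\sum_{\rho'\le\rho}\tau_{u,\rho'}^2)^{1/2}/\rho$. A strand $e=(u,v,\rho)$ has $a_e^2=a_u(\rho)^2+a_v(\rho)^2$. Also,
\begin{equation}\label{eq:slow}
a_u(\rho/2)\le2a_u(\rho)\qquad\text{and}\qquad a_u(\rho_{\min})\ge1 .
\end{equation}
For each $\rho$, map an ordered pair $(u,v)$ to the points $(p_u,a_u(\rho))$ and $(p_v,-a_v(\rho))$ of the plane. Choose the largest power of two $\sigma$ such that the dyadic squares of side $\sigma$ containing the two points are at distance at least $Z^3\sigma$. The pairs with the same two squares form a rectangle $R=(X,Y)$ of \emph{scale} $\sigma$. These rectangles partition the strands, and every strand of $R$ satisfies
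\begin{equation}\label{eq:span}
|d_e(p)|+a_e=\Theta(Z^3\sigma).
\end{equation}
There are $\cO(\log n)$ scales. For each $\rho$ and $\sigma$, each column of the grid is involved in polylogarithmically many rectangles. In particular, each vertex lies in $\lesssim1$ rectangles.

Fix a representative pair of $R$. Call $R$ \emph{near} if this pair has $|z|\le2Z$, and \emph{far} otherwise. In a near rectangle $a_e=\Omega(Z^2\sigma)$, and all pairs have the same $z$ up to $o(1)$. In a far rectangle all pairs have $|z|>Z$ and the same sign of $z$. Both statements survive a change of $\cO(\sigma)$ in $d_e$.

\begin{lemma}\label{lem:eval}
The value and gradient of $\Phi_\tau$, and all loads, can be computed at any point at cost $\lesssim n\beta$.
\end{lemma}
\begin{proof}
Form the decomposition at that point, and proceed as in the multipole method \cite{GR}. Up to the factor $\nu_e$, a strand contributes a function of $p_u,a_u,p_v,a_v$. On a far rectangle this function is linear, up to negligible error. On a near rectangle it is analytic and polynomially bounded in a complex polydisc of radius $\Omega(Z\sigma)$, so its Taylor polynomial of degree $\lceil Z\rceil$ has negligible error. Each monomial needs one product with the matrix of multiplicities or its transpose. Apply Lemma \ref{lem:prod}.
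\end{proof}

\subsection{The shape of a strand}
For $h\in\mathbb R^V$ and a rectangle $R$, put $\bar h=h/\sigma$ if the representative pair $(u,v)$ has $p_u\le p_v$, and $\bar h=-h/\sigma$ otherwise. For a strand $e$ of $R$ from $u$ to $v$, put $h[e]=\bar h_u-\bar h_v$. It measures how far $h$ moves $u$ towards $v$. Let $r=\rho\sigma q$, with the $q$ of the representative, if $R$ is near, and let $r=0$ if $R$ is far. Define the convex function
\[
g(x)=r\,\psi(x/B)+\rho\sigma\max\{0,x-B\}.
\]
It is quadratic on $[-B,B]$. We leave its dependence on $R$ implicit.

\begin{lemma}\label{lem:shape}
Let $e$ be a strand of $R$, and let $|d_e(\by-p)|\le6\sigma$. Under any $\tau^j$, let $D_e(h)$ be the error at $\by+h$ of the linearization of $\phi_e(d_e(\cdot))$ at $\by$. Then $g(h[e])\lesssim D_e(h)\lesssim g(B\,h[e])$.
\end{lemma}
\begin{proof}
View $D_e$ as a convex function of $x=h[e]$. Its slope is $\nu_e\rho\sigma$ times the change in $\tanh z$. Choose the sign of $z$ so that $z$ decreases with $x$. By \eqref{eq:span}, $z\ge-1$ at $x=0$. For $|x|\le2$, the curvature of $D_e$ is $r$ up to polylogarithmic factors. For $x<0$, the absolute slope is $\cO(\rho\sigma(1-\tanh z))=\cO(r)$, where $z$ is taken at $x=0$. For $x>0$, the slope is $\cO(\rho\sigma)$. For $x\ge B/2$ we have $z\le-1$ by \eqref{eq:span}, so the slope is $\Omega(\rho\sigma)$. Integrating gives both bounds.
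\end{proof}

\subsection{Grips}
We next measure how firmly two vertices are held together. Fix a scale $\sigma$ and adjacent vertices $u,v$. Among the strands joining them, choose $e$ to maximize $\theta_eq_e\min\{1,\sigma/a_e\}^2$. This maximum is the \emph{grip} $\gamma_\sigma(uv)$ of the pair, and $\lambda=\min\{a_e,\sigma\}/\Lambda$ is its \emph{tolerance}. Nonadjacent pairs have grip $0$. The pair is \emph{intact} at step $j$ if $|d_e(\pi^j-p)|\le\lambda$, and \emph{broken} otherwise.

\begin{lemma}\label{lem:grip}
For every scale, the following hold.
\begin{enumerate}
\item The sum of $\gamma_\sigma(uv)\,\psi\bigl(d_e(\pi^{j+1}-\pi^j)/\lambda\bigr)$ over the pairs intact at step $j$ is $\lesssim\beta/J^2$.
\item The pairs that are broken at some step of the epoch have total grip $\lesssim\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
An intact pair has $q_e^j=\Theta(q_e)$, and $\gamma_\sigma(uv)=\theta_eq_e(\Lambda\lambda/a_e)^2$. So (1) follows from Lemma \ref{lem:move}. Until a pair first breaks, its increments $|d_e(\pi^{j+1}-\pi^j)|/\lambda$ sum to at least $1$. By convexity, their $\psi$-values sum to at least $1/J$. Summing (1) over the $J$ steps proves (2).
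\end{proof}

Call a vertex \emph{unbalanced} if one of its values $x_i$ lies outside $[1/2,2]$. There are at most $4I\lesssim\beta$ such vertices. We list all their strands at cost $\lesssim n\beta$, and remove them from all rectangles.

We now refine each rectangle. Let $D\le1$ be the largest $|p_u-p_v|$ over $X\times Y$. For a vertex $u$ of $R$, take the largest $\rho'\le\rho$ with $a_u(\rho')\ge D$; it exists by \eqref{eq:slow}. Split $X$ and $Y$ according to this value. This cuts $R$ into $\cO(\log^2n)$ rectangles, which replace it. For each of them, let $\rho^*$ be the larger of the values on its two sides. Let $p_R$ be the left end of the column containing $X$, and define
\begin{gather*}
\theta_R=\rho^*\sigma,\qquad \ell_R(v)=\min\Bigl\{1,\frac{\sigma}{|p_v-p_R|}\Bigr\},\qquad \ell_R=\sum_{v\in V}\ell_R(v),\\
\gamma_R(u,v)=\min\{\gamma_\sigma(uv),\ \theta_R\ell_R(v)\}\qquad\text{for $u$ in $R$ and $v\in V$}.
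\end{gather*}
By \eqref{eq:span}, $n_R\lesssim\ell_R$. Summing a harmonic series over the columns gives $\sum_R\ell_R\lesssim n$. Call $R$ \emph{sparse} if $\theta_R\ge n^\eps/k$, and \emph{dense} otherwise.

\begin{lemma}\label{lem:support}
A sparse rectangle has an empty $k$-core. In a dense rectangle $R$, every vertex $u$ satisfies $\sum_{v\in V}\gamma_R(u,v)\gtrsim1$, and $\gamma_R(u,v)\gtrsim\theta_R$ for every neighbor $v$ of $u$ in $R$.
\end{lemma}
\begin{proof}
Each strand $(u,v,\rho)$ of $R$ has a \emph{twin} $e^*=(u,v,\rho^*)$, and $a_{e^*}\ge D\ge|p_u-p_v|$. We claim that $a_{e^*}=\Theta(Z^3\sigma)$, and that $a_u(\rho^*)\lesssim\sigma$ for every vertex $u$ of $R$. If $\rho^*=\rho$, this is \eqref{eq:span}. Otherwise all the radii $a_u(\rho)$ and $a_u(2\rho^*)$ are less than $D$. Then $D=\Theta(Z^3\sigma)$ by \eqref{eq:span}, and $a_u(\rho^*)\le2D$ by \eqref{eq:slow}. This proves the claim. So $q_{e^*}=\Omega(1)$, and $\theta_{e^*}$ equals $\theta_R$ up to polylogarithmic factors. The last assertion of the lemma follows.

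One endpoint $u$ of each twin has a parameter $\tau_{u,\rho'}\gtrsim\theta_R$ with $\rho'\le\rho^*$. Every twin at $u$ contributes $\gtrsim1$ to $N_{u,\rho'}$, and $N_{u,\rho'}\le2/\tau_{u,\rho'}$. So every strand of $R$ has an endpoint of degree $\lesssim1/\theta_R$ in $R$. If $R$ is sparse, this degree is less than $k$.

Let $R$ be dense, and put $\tau^*=\tau_{u,\rho^*}\le\rho^*a_u(\rho^*)\lesssim\theta_R$. Then $\tau^*<1/4$, so $\tau^*N_{u,\rho^*}\ge1/4$. By \eqref{eq:der}, the sum of $q_e(\tau^*)^2/\theta_e$, over the strands $e$ at $u$ with $\rho_e\ge\rho^*$ and $|z_e|\le Z$, is $\gtrsim1$. Consider one such strand, with other endpoint $v$. Since $\tau^*\le\theta_e$ and $\tau^*\lesssim\sigma\rho_e$, its term is
\[
\lesssim q_e\min\{\theta_e,\sigma\rho_e\}^2/\theta_e\le\gamma_\sigma(uv).
\]
Since $\theta_e\ge\rho^*|p_u-p_v|/Z$, the term is also $\lesssim\theta_R\min\{1,\sigma/|p_u-p_v|\}\lesssim\theta_R\ell_R(v)$. Each pair has $\cO(\log n)$ strands, so $\sum_v\gamma_R(u,v)\gtrsim1$.
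\end{proof}

We list each sparse rectangle completely, by scanning it or by Lemma \ref{lem:list}. This costs $\lesssim\min\{n_R^2,nk\}\le n_R\sqrt{nk}$ and yields at most $kn_R$ strands. Over all sparse rectangles, the cost is $\lesssim n^{2-4\eps}$ and there are $\lesssim nk$ strands.

\section{A Random Skeleton for Each Dense Rectangle}\label{sec:skeleton}
Fix a dense rectangle $R$ and a \emph{resolution} $\kappa\in\{k,2k,4k,\dots\}$. Its \emph{skeleton} is built in three stages.
\begin{enumerate}
\item Give each $v\in V$ an independent exponential variable $\xi_v$ of mean $1$. The \emph{landmark} $L(u)$ of a vertex $u$ of $R$ is the $v$ that minimizes $\xi_v/\gamma_R(u,v)$. So $L(u)=v$ with probability proportional to $\gamma_R(u,v)$.
\item Sample each strand of $R$ with probability $\theta_R/\kappa$. A sampled strand from $u$ to $v$ creates a \emph{link} between $L(u)$ and $L(v)$. The link \emph{uses} the three pairs $L(u)u$, $uv$, and $vL(v)$.
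\item Find $\cO(\sqrt{\log n})$ partitions of the landmarks such that every link lies inside a part of some partition, and any two landmarks in a part are joined by a path of at most $\Lambda/3$ links.
\end{enumerate}
For the third stage, ball growing \cite{Awe} gives parts of diameter $\cO(2^{\sqrt{\log n}}\log n)$ that cut at most a $2^{-\sqrt{\log n}}$ fraction of the links. We repeat it on the links that were cut.

By Lemma \ref{lem:support}, the minimum in the first stage is $\lesssim1$ w.h.p. So only vertices with $\xi_v\lesssim\theta_R\ell_R(v)$ need to be tried. The same lemma gives $\theta_R\ell_R\gtrsim1$. Hence w.h.p.\ there are $\lesssim\theta_R\ell_R\le n^{9\eps}$ such candidates, and there are $\lesssim n^{9\eps}$ dense rectangles. Strands are sampled by sampling pairs of $X\times Y$. So the skeletons of all dense rectangles, at all resolutions, cost $\lesssim n^{1+9\eps}\le n\beta$. We build them at the start of the epoch.

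A strand is \emph{tied} if the landmarks of its endpoints share a part in some partition. It is \emph{implicit} if it lies in the $\kappa$-core of the tied strands.

\begin{lemma}\label{lem:untied}
W.h.p., $R$ has $\lesssim\kappa\ell_R$ strands that are not implicit, and they can be listed at cost $\lesssim\min\{\ell_R^2,(n\kappa\ell_R)^{2/3}\}$.
\end{lemma}
\begin{proof}
Fix the landmarks. There are $N\lesssim\theta_R\ell_R$ of them, and so at most $N^{\cO(N\sqrt{\log n})}$ possible families of partitions. Consider a family that leaves more than $(\kappa/\theta_R)N\log^2n$ strands untied. None of these strands is sampled with probability at most $\exp(-N\log^2n)$. In the family we construct, all sampled strands are tied. By a union bound, it leaves $\lesssim\kappa\ell_R$ strands untied. At most $\kappa n_R$ tied strands lie outside the core.

If $\ell_R^2\le n\kappa$, we scan $R$. Otherwise, let $d=(\kappa^2\ell_R^2/n)^{1/3}\ge\kappa$. Number the parts in binary. For each partition, choose a bit position and require one value of this bit on $X$ and the opposite value on $Y$. Each such choice defines a subrectangle that contains only untied strands. These $(\log n)^{\cO(\sqrt{\log n})}=n^{o(1)}$ subrectangles cover all untied strands. In each, we list the strands outside the $d$-core by Lemma \ref{lem:list}. The core has $\lesssim\kappa\ell_R/d$ vertices, and we scan it. The cost is $\lesssim nd+(\kappa\ell_R/d)^2\lesssim(n\kappa\ell_R)^{2/3}$. Finally, we delete the untied strands and apply Lemma \ref{lem:list} with parameter $\kappa$.
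\end{proof}

For a set $P$ of pairs, let $f_R(P)$ be the sum of $\gamma_R(u,v)$ over all $u$ in $R$ and $v\in V$ with $uv\in P$.

\begin{lemma}\label{lem:hit}
For a fixed set $P$, the expected number of vertices $u$ of $R$ with $uL(u)\in P$ is $\lesssim f_R(P)$. The expected number of links that use a pair of $P$ is $\lesssim f_R(P)/\kappa$.
\end{lemma}
\begin{proof}
We have $\Pr[L(u)=v]=\gamma_R(u,v)/\sum_{v'}\gamma_R(u,v')$. By Lemma \ref{lem:support}, the denominator is $\gtrsim1$, which proves the first claim. It is also $\gtrsim\theta_R\deg_R(u)$. The expected number of sampled strands at $u$ is $\theta_R\deg_R(u)/\kappa$, independently of $L(u)$. This bounds the links whose first or third pair is in $P$. For the middle pair, use $\theta_R\lesssim\gamma_R(u,v)$.
\end{proof}

The function $\Phi_{\tau^j}$ is strictly convex in the difference across each edge. So these differences at $\pi^j$ are determined at the start of the epoch and do not depend on the skeletons. Hence Lemma \ref{lem:hit} applies to sets of pairs defined from the points $\pi^j$.

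At step $j$, a vertex $u$ of $R$ is \emph{lost} if $uL(u)$ is broken. A skeleton is \emph{sound} if it has at most $\kappa/4$ lost vertices and all pairs used by its links are intact. Soundness is checked directly from $\pi^j$. A skeleton with $\kappa>n$ has no implicit strands; we regard it as sound and ignore its landmarks and links. At each step, every dense rectangle uses its sound skeleton of least resolution. We list the strands that are not implicit when that skeleton is first used. We also list the strands at lost vertices, by scanning.

\begin{lemma}\label{lem:cost}
The expected cost of all listing in an epoch is $\lesssim n^{2-4\eps}$. At each step, the expected number of strands that are not implicit or have a lost endpoint is $\lesssim n\beta$.
\end{lemma}
\begin{proof}
Let $f_R=f_R(P)$, where $P$ is the set of pairs that are ever broken at the scale of $R$. By Lemma \ref{lem:grip}(2), $\sum_Rf_R\lesssim\beta$. Resolution $2\kappa$ is used only if resolution $\kappa$ is unsound at some step. By Lemma \ref{lem:hit}, this has probability $\lesssim\min\{1,f_R/\kappa\}\le(f_R/\kappa)^{2/3}$. So the expected number of listed strands at a step is $\lesssim n\beta+\sum_R(k+f_R)\ell_R\lesssim n\beta$. This also bounds the cost of scanning lost vertices in a step.

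At resolution $k$, Lemma \ref{lem:untied} costs at most $(\ell_R^2)^{1/4}(nk\ell_R)^{1/2}=\ell_R\sqrt{nk}$. These terms sum to $\lesssim n^{2-4\eps}$. By H\"older's inequality, the higher resolutions have expected cost
\[
\lesssim\sum_R(nf_R\ell_R)^{2/3}\le n^{2/3}\Bigl(\sum_Rf_R\Bigr)^{2/3}\Bigl(\sum_R\ell_R^2\Bigr)^{1/3}\lesssim n^{4/3}\beta^{2/3}=n^{2-4\eps}.
\]
The overhead of Lemma \ref{lem:list} is $\lesssim Jnk$, which is smaller.
\end{proof}

The skeletons also locate the next minimizer. Let $\cK$ be the convex set of all $\pi\in[0,1]^V$ for which $h=\pi-\pi^j$ satisfies two conditions. First, $|\bar h_L-\bar h_{L'}|\le3/\Lambda$ for every link $LL'$ of every skeleton in use. Second,
\begin{equation}\label{eq:budget}
\sum_{R\text{ dense}}\ \sum_{u\text{ in }R,\ u\text{ not lost}}\psi\bigl(\bar h_u-\bar h_{L(u)}\bigr)\le kn^{-\eps}.
\end{equation}

\begin{lemma}\label{lem:trust}
For each step $j$, we have $\pi^{j+1}\in\cK$ with probability $1-o(1)$.
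\end{lemma}
\begin{proof}
Recall that $\beta/J^2\le kn^{-2\eps}$. We bound both kinds of failure over all $\cO(\log n)$ resolutions at once. Let $P$ consist of the intact pairs whose difference changes by more than their tolerance in this step. By Lemmas \ref{lem:grip}(1) and \ref{lem:hit}, the expected number of links that use a pair of $P$, over all rectangles, is $\lesssim n^{-2\eps}$. If there is none, the first condition holds, because tolerances are at most $\sigma/\Lambda$. Since $\Pr[L(u)=v]\lesssim\gamma_\sigma(uv)$, Lemma \ref{lem:grip}(1) shows that the left side of \eqref{eq:budget} has expectation $\lesssim kn^{-2\eps}$. Apply Markov's inequality.
\end{proof}

\section{Executing a Step}\label{sec:step}
We now minimize $\Phi=\Phi_{\tau^{j+1}}$ over $\cK$ without reading most implicit strands. A vertex $u$ of $R$ that is not lost is a \emph{mover} at $\pi\in\cK$ if $|\bar h_u-\bar h_{L(u)}|>1$ for $h=\pi-\pi^j$. By \eqref{eq:budget}, each point of $\cK$ has at most $kn^{-\eps}$ movers, over all rectangles together.

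The algorithm \emph{exposes} a vertex in a rectangle by listing its strands there. It exposes all lost vertices, and the movers of $n^{o(1)}$ points. An implicit strand is \emph{active} if neither endpoint is exposed. Let $\deg(u)$ be the number of active strands at $u$ in $R$. The implicit strands form a $\kappa$-core, and at most $\kappa/4+o(k)$ vertices of $R$ are exposed. So either $\deg(u)=0$ or $\deg(u)\ge\kappa/2$. We ignore vertices of the first kind.

\subsection{A sparse lower model}
Let $\by\in\cK$ be a point whose movers are all exposed. An active strand is tied and the skeleton is sound. So it satisfies $|d_e(\pi^j-p)|\le3\sigma$ and $|d_e(\by-\pi^j)|\le3\sigma$, and Lemma \ref{lem:shape} applies to it.

Let $(\tilde E,\tilde w)$ be the sparsifier of the active strands of $R$ from Lemma \ref{lem:spars}. For $\pi\in\cK$ and $h=\pi-\by$, define
\[
G_R(\pi)=\min_\zeta\Bigl\{\sum_{u\in X}\deg(u)\,g(\bar h_u-\zeta_u)+\sum_{uv\in\tilde E}\tilde w_{uv}\,g(\zeta_u-\zeta_v)+\sum_{v\in Y}\deg(v)\,g(\zeta_v-\bar h_v)\Bigr\},
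\]
where the minimum is over all $\zeta$ with $|\zeta_u-\bar h_{L(u)}|\le8$ for every $u$. An active strand has $|\bar h_{L(u)}-\bar h_{L(v)}|\le2$, and hence $|\zeta_u-\zeta_v|\le18$. Since $g$ is quadratic on this range, the middle sum is within a factor $2$ of the corresponding sum over all active strands.

The \emph{model} $M_\by$ is obtained from $\Phi$ by linearizing every active strand at $\by$ and adding $\chi\sum_RG_R$. Here $\chi=n^{-o(1)}$ is fixed in the next proof. The model is convex. For a convex function $M$, let $\mathcal D_M(\bz,\bz')$ be $M(\bz')-M(\bz)$ minus the directional derivative of $M$ at $\bz$ along $\bz'-\bz$. This quantity is nonnegative and linear in $M$.

\begin{lemma}\label{lem:model}
The model has the following properties.
\begin{enumerate}
\item For $\pi\in\cK$ and $h=\pi-\by$, we have $0\le\Phi(\pi)-M_\by(\pi)\lesssim\sum_{e\text{ active}}g(B\,h[e])$.
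\item Let $\bz,\bz'\in\cK$, and let $A$ be a set of active strands whose endpoints are not movers at $\bz$. Then $\mathcal D_{M_\by}(\bz,\bz')\gtrsim\sum_{e\in A}g\bigl((\bz'-\bz)[e]/6\bigr)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The upper bound follows from Lemma \ref{lem:shape}, because $G_R\ge0$. For the lower bound, we show that $G_R(\pi)=\cO(\sum_eg(h[e]))$, with the sum over the active strands of $R$. By Lemma \ref{lem:shape}, a suitable $\chi=n^{-o(1)}$ then works.

Let $o_u=\bar h_u-\bar h_{L(u)}$. We have $|o_u|\le2$ unless $u$ is a mover at $\pi$. Take $\zeta_u$ to be the allowed value closest to $\bar h_u$, and call $u$ \emph{clipped} if $|o_u|>8$. A strand with no clipped endpoint has $\zeta_u-\zeta_v=h[e]$. Now let $u\in X$ be clipped; the side $Y$ is symmetric. Since $\deg(u)\ge\kappa/2$, at least half of its active strands lead to vertices that are not movers at $\pi$. Each such strand has $|h[e]-o_u|\le4$. So $h[e]$ has the sign of $\bar h_u-\zeta_u$, and $|h[e]|\ge\max\{4,|\bar h_u-\zeta_u|\}$. Therefore $g(h[e])\ge g(\bar h_u-\zeta_u)$ and $g(h[e])\ge g(18)/21$. Up to a constant factor, these strands pay for the term of $u$ and for the terms $g(\zeta_u-\zeta_v)$ of all its active strands.

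(2) Let $\zeta$ and $\zeta'$ attain the minima at $\bz$ and $\bz'$. Interpolating between them bounds the directional derivative of $G_R$ from above. So $\mathcal D_{G_R}(\bz,\bz')$ is at least the sum of the corresponding quantities for the individual terms. Directly from the definition of $g$,
\[
\mathcal D_g(x_0,x_0+x)\ge g(x/2)\qquad\text{whenever }|x_0|\le B/2 .
\]
If $u$ is not a mover at $\bz$, the argument of its term is at most $10$ in absolute value there, so this inequality applies. The middle sum is a quadratic form. It contributes at least half of $\sum_eg(y_e)$, where $y_e$ is the change in $\zeta_u-\zeta_v$ and $e$ ranges over the active strands. For $e\in A$, let $y_u$ and $y_v$ be the changes in the arguments of the terms of its endpoints. Then $(\bz'-\bz)[e]=y_u+y_e+y_v$. By convexity, $g((\bz'-\bz)[e]/6)$ is at most the average of $g(y_u/2)$, $g(y_e/2)$, and $g(y_v/2)$. Summing over $A$ proves the claim.
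\end{proof}

\subsection{The iteration}
We combine models by the estimate sequence method \cite{Nes,AT}. Start with $\bx_0=\pi^j$ and $\Psi_0=M_{\pi^j}$, and let $\bz_0$ minimize $\Psi_0$ over $\cK$. For a step size $\eta$, iteration $i$ does the following.
\begin{enumerate}
\item Expose the movers at $\bz_i$, and put $\by_i=(1-\eta)\bx_i+\eta\bz_i$.
\item Put $\Psi_{i+1}=(1-\eta)\Psi_i+\eta M_{\by_i}$, and let $\bz_{i+1}$ minimize $\Psi_{i+1}$ over $\cK$.
\item Put $\bx_{i+1}=(1-\eta)\bx_i+\eta\bz_{i+1}$.
\end{enumerate}
The point $\by_i$ is a convex combination of $\pi^j,\bz_0,\dots,\bz_i$. So its movers are exposed, as the model requires.

\begin{lemma}\label{lem:iter}
For a suitable $\eta=n^{-o(1)}$, this procedure minimizes $\Phi$ over $\cK$ in $n^{o(1)}$ iterations. Its expected cost is $\lesssim n\beta$.
\end{lemma}
\begin{proof}
Let $h=\bz_{i+1}-\bz_i$, and let $S$ be the sum of $g(h[e]/6)$ over the strands active in iteration $i$. These strands were active in all earlier models, and their endpoints are not movers at $\bz_i$. Let $K=n^{o(1)}$ bound the factors hidden in Lemma \ref{lem:model}. The function $\Psi_i$ is a convex combination of models, and $\bz_i$ minimizes it. So Lemma \ref{lem:model}(2) gives $\Psi_i(\bz_{i+1})\ge\Psi_i(\bz_i)+S/K$. Hence
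\[
\Psi_{i+1}(\bz_{i+1})\ge(1-\eta)\Psi_i(\bz_i)+\eta M_{\by_i}(\bz_{i+1})+(1-\eta)S/K .
\]
Take $\eta=1/(12BK^2)$. Since $\bx_{i+1}-\by_i=\eta h$, Lemma \ref{lem:model}(1) and convexity give
\[
\Phi(\bx_{i+1})\le M_{\by_i}(\bx_{i+1})+6BK\eta S\le(1-\eta)\Phi(\bx_i)+\eta M_{\by_i}(\bz_{i+1})+S/(2K).
\]
Subtracting, we see that each iteration multiplies $\Phi(\bx_i)-\Psi_i(\bz_i)$ by at most $1-\eta$. This difference starts polynomially bounded, and $\Psi_i(\bz_i)\le\min_\cK\Phi$. So $\log^3n/\eta$ iterations make the error negligible. (If $\bz_i$ is only an approximate minimizer, use a difference quotient with a negligible step in place of the directional derivative.)

Exposing the movers of one point costs $\lesssim nk$. So by Lemma \ref{lem:cost}, the expected number of inactive strands is $\lesssim n\beta$. The linear part of a model is the gradient from Lemma \ref{lem:eval} minus the contribution of these strands. The degrees and sparsifiers come from Lemmas \ref{lem:prod} and \ref{lem:spars}. Taking the values $\pm\sigma\zeta_u$ as extra variables, minimizing $\Psi_i$ over $\cK$ is a program of the form in Lemma \ref{lem:convex}. It has $\lesssim n\beta$ terms in expectation, and \eqref{eq:budget} is its additional constraint.
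\end{proof}

We keep $\cO(\log n)$ independent copies of all skeletons. At each step we run Lemma \ref{lem:iter} with each copy, and keep the point with the least value of $\Phi$. By Lemma \ref{lem:trust}, this point is $\pi^{j+1}$ w.h.p. An epoch therefore has expected cost $\lesssim n^{2-4\eps}+Jn\beta\lesssim n^{2-4\eps}$. By Lemma \ref{lem:schedule}, an instance has expected cost $\lesssim n^{2-\eps}$. This completes the proof of Theorem \ref{thm:batch}, and hence of Theorem \ref{thm:vital}.

\section{Lower Bounds}\label{sec:lower}
We first encode single-source maximum flow by vitalities. Let $H$ be a directed weighted graph on $n$ vertices with a root $r$. Let $W$ exceed its total capacity, and let $\lambda(v)$ be the maximum flow value from $r$ to $v$.

\paragraph*{Construction of $G(H)$:} Add new vertices $s$ and $t$ and the edge $(s,r)$. For every vertex $v\ne r$ of $H$, add the edges $(s,v)$ and $(v,t)$. All new edges have capacity $W$.

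\begin{lemma}\label{lem:gadget}
The vitality of $(s,v)$ in $G(H)$ is $W-\lambda(v)$.
\end{lemma}
\begin{proof}
Every $(s,t)$-cut pays $W$ for each vertex of $H$ other than $r$. The cut that omits only $t$ pays nothing else, so $f^*=(n-1)W$. Deleting $(s,v)$ saves $W$ in exactly the cuts that omit $v$. A cheapest such cut contains $r$, and it pays $\lambda(v)<W$ inside $H$.
\end{proof}

The other two reductions use layered networks, in the spirit of \cite{KT,AGI}. Take layers $V_1,V_2,V_3$. Join $r$ to each vertex of $V_1$ with capacity $1$, and give all edges between layers capacity $n$. For $v\in V_3$, the value $\lambda(v)$ then counts the vertices of $V_1$ that reach $v$.

For Orthogonal Vectors, let $V_1$ and $V_3$ be the two lists of $n$ vectors, and let $V_2$ be the coordinates. Join each vector to its nonzero coordinates, directing edges from $V_1$ to $V_2$ to $V_3$. An orthogonal pair exists if and only if $\lambda(v)<n$ for some $v\in V_3$.

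For triangle detection, let each layer be a copy of the vertex set, and join consecutive layers along the edges of the graph. Compute $\lambda$ once as it is, and once after also joining $V_1$ to $V_3$ along the edges. A vertex $v$ lies in a triangle if and only if $\lambda(v)$ grows by less than the degree of $v$. Together with Lemma \ref{lem:gadget}, this proves Theorem \ref{thm:lower}.

In particular, an $m^{1+o(1)}$ time algorithm for all vitalities would detect triangles in $n^{2+o(1)}$ time. Also, $n^{1-\delta}$ maximum flows on sparse graphs, for any constant $\delta>0$, would solve Orthogonal Vectors of dimension $n^{o(1)}$ in truly subquadratic time.

\appendix
\section{Proofs of the Subroutines}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:list}]
If $d>n/8$, we scan the rectangle. Otherwise, we use the hashing idea of \cite{GM}. Requests whose values of $d$ agree within a factor $2$ are served together, with the largest such value as the hashing parameter. Split $V$ at random into $4d$ blocks of nearly equal size. For every vertex of the rectangle and every block, we compute the number of its neighbors in the block and the sum of their indices. Deleted edges are subtracted directly.

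For $Q$ requests, one block needs the product of an $n\times\cO(n/d)$ matrix and an $\cO(n/d)\times\cO(Q)$ matrix, for each side. Put $N=(n/d)^{1/(8\eps)}\le n$. Since $8\eps\le\alpha$, splitting into products with outer dimensions $N$ takes time $\lesssim n(Q+N)$. Over all blocks, the time is $\lesssim ndQ+ndN$, and $dN\le nk$. This gives the stated cost and overhead.

We use $\cO(\log n)$ independent splittings. If a vertex has fewer than $d$ remaining neighbors, then w.h.p.\ each of them is alone in its block in some splitting, and the counters reveal it. We output these edges, subtract them from the counters of their other endpoints, and continue. Always processing the first eligible vertex makes the order independent of the splittings, so a union bound applies.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:spars}]
We follow Koutis and Xu \cite{KX}. Remove polylogarithmically many successive spanners of stretch $\cO(\log n)$ and keep them. Every other edge has inverse polylogarithmic effective resistance. So keeping each other edge with probability $1/2$, at twice its weight, changes the form by a factor $1\pm1/\log^2n$ w.h.p. We repeat this on the sampled edges, and after $\cO(\log n)$ levels none is left. The samples are random masks on the common matrix, drawn afresh for each call and shared by all instances.

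It remains to build spanners from products. Given a vertex set $S$, every vertex can find a neighbor in $S$, if it has one, with polylogarithmically many products. Indeed, subsample $S$ at all rates $2^{-i}$, repeat $\cO(\log n)$ times, and compute neighbor counts and index sums. Edges already removed are subtracted directly.

The spanner algorithm of \cite{BS} has $\cO(\log n)$ rounds, and in each round every cluster survives with probability $1/2$. A vertex of a dying cluster needs one neighbor in a surviving cluster, which is the task above. If it has none, it needs one neighbor in each adjacent cluster, and w.h.p.\ there are $\cO(\log n)$ of these. We find them by performing the task for $\cO(\log^2n)$ random unions of clusters, each cluster being included with probability $1/\log n$. Lemma \ref{lem:prod} bounds the cost.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:convex}]
Replace each function $f$ by its piecewise linear interpolation $\bar f\ge f$. The breakpoints are the current argument, the ends of the interval, and the points at distances $\delta,2\delta,4\delta,\dots$ from the current argument, for a negligible $\delta$. Take the current argument as origin. For every $x$ with $|x|\ge\delta$ there is a breakpoint between $x/2$ and $x$. So convexity gives $\bar f(x/2)-f(0)\le(f(x)-f(0))/2$. Hence minimizing the interpolated sum halves the error, and polylogarithmically many repetitions suffice.

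The interpolated problem is the dual of a minimum cost circulation problem with $\lesssim M$ edges and numbers of polylogarithmic length. An optimal circulation is found in time $\lesssim M$ by \cite{CKL}. Optimal dual values are then shortest path distances in the residual graph, which take nearly linear time \cite{BNW}.

An additional constraint is moved into the objective with a Lagrange multiplier, which is polynomially bounded because of the slack. If the multiplier $0$ gives a feasible solution, we return it. Otherwise, bisection finds two negligibly close multipliers whose solutions lie on opposite sides of the bound. We combine the two solutions with weights for which their constraint values average to the bound. By convexity, the result is feasible and optimal up to negligible error.
\end{proof}

\end{document}
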